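\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newtheorem{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{A degree--genus inequality for minimal Legendrian surfaces\\ and pseudoholomorphic curves in the unit sphere}
\author{Claude}
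\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Closed minimal Legendrian surfaces in $\Sph^5$ are the links of special Lagrangian cones in $\C^3$. They can have arbitrarily large genus, but the rigidity theorems for them reach only spheres and tori. We prove that the area always bounds the genus: if the area is $2\pi d$, then $g\le\frac12(d-1)(d-2)$, as for a plane algebraic curve of degree $d$. The quadratic order is optimal. This inequality, with the classical correction for singular points, and B\'ezout's inequality both hold for pseudoholomorphic curves in $\Sph^6$. Hence three-dimensional special Lagrangian and associative cones of bounded density have finitely many topological types. We also prove quadratic genus bounds in all closed K\"ahler--Einstein surfaces, Sasakian Einstein $5$-manifolds and nearly K\"ahler manifolds.
\end{abstract}

\section{Introduction}

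\subsection{Minimal Legendrian surfaces and calibrated cones}
A surface in $\Sph^5\subset\C^3$ is \emph{Legendrian} if it is orthogonal to the Hopf circles. A connected Legendrian surface is minimal exactly when its cone is special Lagrangian for some phase \cite{HL}. Such cones model the singularities of special Lagrangian $3$-folds \cite{Jo}. They belong to the larger class of associative cones in $\R^7$, whose links are the pseudoholomorphic curves of the nearly K\"ahler sphere $\Sph^6$ \cite{Bry}. In both cases the density of the cone is the area of its link divided by $4\pi$.

There are many examples. Besides the great sphere and infinitely many tori \cite{Ha1}, there are the surfaces of higher genus glued by Haskins and Kapouleas \cite{HK}, and the embedded surfaces that Heller, Pedit and Ouyang \cite{HPO} built on Fermat curves.

\subsection{Rigidity and the problem of a priori bounds}
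Let $\mathbf B$ denote the second fundamental form. Luo and Sun \cite{LS} studied the first gap of $|\mathbf B|^2$ for contact stationary Legendrian (CSL) submanifolds, a class which contains the minimal ones. They conjectured the following statement, which is due to \cite{YKM} for $n=2$ and was recently proved in \cite{LSY} for $n\ge3$.

\begin{known}[Yamaguchi--Kon--Miyahara, Luo--Sun--Yin]
A closed connected minimal Legendrian submanifold of $\Sph^{2n+1}$ with $|\mathbf B|^2\le (n-1)(n+2)/n$ is totally geodesic or covers a Calabi torus.
\end{known}

For surfaces, pinching can be traded for embeddedness of the Hopf projection \cite{LMY}.

\begin{known}[Luo--Ma--Yin]
An embedded minimal Lagrangian torus in $\mathbb{CP}^2$ is congruent to the Clifford torus.
\end{known}

These theorems identify the simplest cones. To control the others one needs an estimate in terms of the area alone, because the density is the quantity that is bounded a priori at a singular point of a calibrated cycle. So we ask:
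\begin{quote}
\emph{Does the area of a closed minimal Legendrian surface bound its genus, or equivalently $\int|\mathbf B|^2$?}
\end{quote}
For general minimal surfaces in spheres it does not, since Lawson's surfaces $\xi_{g,1}\subset\Sph^3$ all have area less than $8\pi$ \cite{Ku}. For minimal Legendrian tori, Haskins \cite{Ha2} showed that the area bounds the spectral genus. Bellettini and Rivi\`ere \cite{BR}, and more generally De Lellis, Spadaro and Spolaor \cite{DSS}, proved that the link of a cone has finitely many singular points, without a bound on their number. Doan and Walpuski \cite{DW} studied the same question for pseudoholomorphic curves in dimension six, and obtained genus bounds when the almost complex structure satisfies a rigidity hypothesis. This does not cover $\Sph^6$, where $G_2$ moves every curve. To our knowledge no genus bound, explicit or not, was known in $\Sph^5$ or $\Sph^6$.

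\subsection{Main results}
For a closed surface $\Sigma$ in a unit sphere we put
\[
d=\frac{\Area(\Sigma)}{2\pi}.
\]
This number need not be an integer.

\begin{theorem}\label{thm:leg}
Let $\Sigma$ be a closed connected immersed minimal Legendrian surface of genus $g$ in $\Sph^5$. Then
\[
g\le\frac{(d-1)(d-2)}2 .
\]
Equivalently, $\int_\Sigma|\mathbf B|^2\le\frac1\pi\Area(\Sigma)\bigl(\Area(\Sigma)-4\pi\bigr)$.
\end{theorem}

This follows from a statement about singular, possibly disconnected curves in $\Sph^6$. A curve is \emph{simple} if it is injective outside a finite set, and $m_x$ denotes its multiplicity at $x$ (see Definition \ref{def:curve}).

\begin{theorem}\label{thm:main}
\begin{enumerate}
\item Every simple closed pseudoholomorphic curve $\Sigma\to\Sph^6$ satisfies
\begin{equation}\label{eq:main}
-\chi(\Sigma)+\sum_x m_x(m_x-1)\le d(d-3).
\end{equation}
\item If two such curves, of areas $2\pi d$ and $2\pi d'$, meet in a finite set, then $\sum_x m_xm'_x\le dd'$.
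\end{enumerate}
\end{theorem}

\begin{cor}\label{cor:cones}
Consider an associative cone in $\R^7$, for instance a special Lagrangian cone in $\C^3$, with density $\Theta$ at the vertex. It may be singular and have integer multiplicities. Then the genera of the irreducible components of its link and the number of singular points of the link add up to at most $2\Theta(\Theta-1)$. The links of cones of bounded density fall into finitely many homeomorphism types.
\end{cor}

The growth rate in Theorem \ref{thm:leg} cannot be lowered.

\begin{theorem}\label{thm:sharp}
For every large integer $k$ there is a simple closed connected immersed minimal Legendrian surface in $\Sph^5$ with $g=\frac12(k-1)(k-2)$ and $d<3k$.
\end{theorem}

\begin{rem}
So the largest genus attainable with area at most $A$ lies between $(1-o(1))A^2/(72\pi^2)$ and $A^2/(8\pi^2)$. We do not determine the best constant. The surfaces of Theorem \ref{thm:sharp} may well be those of \cite{HPO}. We construct them by another method in order to prove the area estimate here, using the reflection principle of S.~H. Wang \cite{Wa}.
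\end{rem}

The symmetry of the sphere is needed only for the explicit constants.

\begin{theorem}\label{thm:general}
In each of the following cases there is a constant $C$, depending only on the ambient manifold, such that every closed immersed surface $\Sigma$ of the given type satisfies $-\chi(\Sigma)\le C\Area(\Sigma)^2$:
\begin{enumerate}
\item pseudoholomorphic curves in a closed nearly K\"ahler manifold of any dimension;
\item minimal Lagrangian surfaces in a closed K\"ahler--Einstein surface;
\item minimal Legendrian surfaces in a closed Sasakian Einstein $5$-manifold.
\end{enumerate}
\end{theorem}

The main observation is that, for a pseudoholomorphic curve $F:\Sigma\to\Sph^6$, the function $\log(1-\ip{F(p)}{F(q)})$ is quasi-plurisubharmonic on the complex surface $\Sigma\times\Sigma$, with a universal constant. Its pole is the diagonal, whose self-intersection number is $\chi(\Sigma)$.

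Several ideas come from earlier work. The function $\ip{F(p)}{F(q)}$ is used in the maximum principle arguments of Brendle \cite{Bre} and Luo--Ma--Yin \cite{LMY}. Plurisubharmonic functions with a logarithmic pole at one point of an almost complex manifold are due to Chirka (see \cite{IR}). Bounding singularities by the self-intersection of a positive current is Demailly's method \cite{De1}.

\medskip
\noindent\textbf{Organization:} Section 2 recalls what we need about curves and currents. Theorems \ref{thm:leg} and \ref{thm:main} are proved in Section 3, and Theorem \ref{thm:general} in Section 4. Section 5 contains the proof of Corollary \ref{cor:cones}, two further consequences and two conjectures. The Appendix proves Theorem \ref{thm:sharp}.

\section{Preliminaries}

\subsection{Pseudoholomorphic curves}
Let $(N,J)$ be a closed almost Hermitian manifold. For a map $F$ from a Riemann surface, $F_1$ and $F_2$ denote the derivatives along the real and imaginary axes of a holomorphic coordinate.

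\begin{defn}\label{def:curve}
A \emph{closed pseudoholomorphic curve} is a map $F:\Sigma\to N$ from a closed, possibly disconnected Riemann surface, nonconstant on each component, with $F_2=JF_1$. Let $m(p)\ge1$ be the vanishing order of $F-F(p)$ at $p$. The \emph{multiplicity} at $x\in N$ is $m_x=\sum_{F(p)=x}m(p)$.
\end{defn}

We use two standard facts \cite{MW}, \cite[Chapter 2 and Appendix E]{MS}. First, in coordinates centred at $p$ and $F(p)$, with $m=m(p)$,
\begin{equation}\label{eq:branch}
F(z)=\Re(cz^m)+E(z),\qquad |dE(z)|\le C|z|^m,
\end{equation}
for a nonzero complex vector $c$. Second, every closed curve is the composition of a holomorphic branched covering with a simple curve. If $F$ is an immersion, the covering is unbranched.

\subsection{The six-sphere and minimal Legendrian surfaces}
On $\R^7=\R\oplus\C^3$ let $\phi=dx_0\wedge\omega_0+\Re(dz_1\wedge dz_2\wedge dz_3)$, where $\omega_0$ is the K\"ahler form. The cross product defined by $\ip{x\times y}{z}=\phi(x,y,z)$ satisfies
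\[
|x\times y|^2=|x|^2|y|^2-\ip xy^2,\qquad x\times(x\times y)=\ip xy x-|x|^2y .
\]
The almost complex structure of $\Sph^6$ is $J_xX=x\times X$. For a pseudoholomorphic map, differentiating $F_2=F\times F_1$ and $F_1=-F\times F_2$ gives
\begin{equation}\label{eq:harm}
F_{11}+F_{22}=-2|F_1|^2F .
\end{equation}

Let $F:\Sigma\to\Sph^5$ be a connected minimal Legendrian surface and $e_1,e_2$ a local orthonormal tangent frame. Then $(F,e_1,e_2)$ is a unitary frame, and its determinant is locally constant \cite{HL}. After multiplying $F$ by a unit scalar the determinant is $\pm1$. We orient $\Sigma$ by requiring it to be $1$. Then $F\times e_1=e_2$, so $F$ is a pseudoholomorphic curve in $\Sph^6$.

\subsection{Positive currents}
We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$. On a Riemann surface $dd^cf=\frac1{4\pi}\Delta f\,dA$ and $dd^c\log|z|^2=\delta_0$. The next lemma collects the definition of the Monge--Amp\`ere measure and the comparison theorem for Lelong numbers \cite[Chapter III, \S\S3, 4, 7]{De2}.

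\begin{lem}\label{lem:MA}
Let $R$ be a closed positive $(1,1)$-current on a compact K\"ahler surface, whose local potentials are locally bounded outside a finite set.
\begin{enumerate}
\item The product $R\wedge R$ is a well-defined positive measure. It is the usual product where $R$ is smooth, and its total mass is the square $\{R\}^2$ of the cohomology class of $R$.
\item Suppose that $R=dd^c\psi$ near $P$ with $\psi\le\log(|f_1|^2+|f_2|^2)+C$, where $f_1,f_2$ are holomorphic with an isolated common zero at $P$. Then $R\wedge R(\{P\})\ge\dim\mathcal O_P/(f_1,f_2)$.
\end{enumerate}
\end{lem}

\section{Genus bounds for closed curves in the unit sphere}

For a closed curve $F:\Sigma\to N$, let $\omega_1,\omega_2$ be the pullbacks of $\frac1{4\pi}dA$ from the two factors of $\Sigma\times\Sigma$, where $dA$ is the induced area form. They are smooth, closed and semipositive. Put $\theta=\Area(\Sigma)/4\pi$.

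\begin{lem}\label{lem:key}
Let $N=\Sph^6$ and $u(p,q)=1-\ip{F(p)}{F(q)}$. On the set $\{u>0\}$ the form
\[
\Xi=dd^c\log u+\tfrac32(\omega_1+\omega_2)
\]
satisfies $\Xi\ge0$ and $\Xi\wedge\Xi\ge\frac12\,\omega_1\wedge\omega_2$.
\end{lem}

\begin{proof}
Put $x=F(p)$, $y=F(q)$ and $t=\ip xy$. By continuity we may assume that $|t|<1$ and that $F$ is an immersion at $p$ and $q$. With $r=\sqrt{1-t^2}$, define unit vectors $n,n',\nu$ by
\[
y=tx+rn,\qquad n'=rx-tn,\qquad \nu=x\times n .
\]
Then $x=ty+rn'$, $\ip n{n'}=-t$ and $y\times n'=-\nu$. Let $W=\{x,n,\nu\}^\perp$. It is the orthogonal complement of the complex line spanned by $n,\nu$ in $T_x\Sph^6$, and also of the complex line spanned by $n',\nu$ in $T_y\Sph^6$. So both $J_x$ and $J_y$ preserve $W$.

Take a holomorphic disc through $(p,q)$, with coordinate Laplacian $\Delta$. Let $X\in T_x\Sph^6$ and $Y\in T_y\Sph^6$ be the images of its first coordinate vector. With $X',Y'\in W$ and $\alpha,\beta\in\R^2$ we can write
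\begin{align*}
X&=\alpha_1n+\alpha_2\nu+X', & J_xX&=-\alpha_2n+\alpha_1\nu+x\times X',\\
Y&=\beta_1n'-\beta_2\nu+Y', & J_yY&=-\beta_2n'-\beta_1\nu+y\times Y'.
\end{align*}
The gradient of $t$ on the disc is $r(\alpha_1+\beta_1,-\alpha_2-\beta_2)$, so
\[
|\nabla t|^2=(1-t^2)|\alpha+\beta|^2 .
\]
By \eqref{eq:harm},
\begin{align*}
\Delta t&=-2t(|X|^2+|Y|^2)+2\ip XY+2\ip{J_xX}{J_yY}\\
&=-2t(|X|^2+|Y|^2)-2(1+t)\,\alpha\cdot\beta+2Q,
\end{align*}
where
\[
Q=\ip{X'}{Y'}+\ip{x\times X'}{y\times Y'}=\ip{x\times X'}{(x+y)\times Y'} .
\]
In particular
\begin{equation}\label{eq:Q}
|Q|\le\sqrt{2(1+t)}\;|X'|\,|Y'| .
\end{equation}
In $\Delta\log u=-\Delta t/(1-t)-|\nabla t|^2/(1-t)^2$ the terms containing $\alpha\cdot\beta$ cancel. Since $|\alpha|^2=|X|^2-|X'|^2$ and $|\beta|^2=|Y|^2-|Y'|^2$, what remains is
\begin{equation}\label{eq:levi}
\Delta\log u=-|X|^2-|Y|^2+\frac{(1+t)(|X'|^2+|Y'|^2)-2Q}{1-t}.
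\end{equation}

The ratios $\xi=|X'|/|X|$ and $\eta=|Y'|/|Y|$ lie in $[0,1]$. They depend only on $(p,q)$, because the tangent planes are complex lines. Set
\[
a=\frac{1+t}{1-t}\,\xi^2,\qquad b=\frac{1+t}{1-t}\,\eta^2 .
\]
By \eqref{eq:levi}, the Hermitian matrix of $4\pi\Xi$ with respect to unit tangent vectors of the two factors has the form
\[
\begin{pmatrix}a+\frac12&c\\ \bar c&b+\frac12\end{pmatrix}.
\]
By \eqref{eq:Q},
\[
|c|^2\le\frac{2(1+t)}{(1-t)^2}\,\xi^2\eta^2=ab+\frac{1+t}{1-t}\,\xi^2\eta^2\le ab+\frac{a+b}2 .
\]
So the matrix has positive diagonal entries and determinant at least $\frac14$. Finally, $\Xi\wedge\Xi$ is $2\,\omega_1\wedge\omega_2$ times this determinant.
\end{proof}

We state the global step for any ambient manifold, since it is used again in Section 4.

\begin{prop}\label{prop:global}
Let $F:\Sigma\to N$ be a simple closed curve. Let $u$ be a smooth function on $\Sigma\times\Sigma$ lying between two positive multiples of $\dist(F(p),F(q))^2$. Suppose that for some constants $K,\varepsilon\ge0$ we have, on $\{u>0\}$,
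\[
\Xi:=dd^c\log u+K(\omega_1+\omega_2)\ge0,\qquad\Xi\wedge\Xi\ge\varepsilon\,\omega_1\wedge\omega_2 .
\]
Then
\[
-\chi(\Sigma)+\sum_xm_x(m_x-1)\le(2K^2-\varepsilon)\theta^2-4K\theta .
\]
\end{prop}

\begin{proof}
Since $F$ is simple, $u$ vanishes only on the diagonal $\mathcal D$ and at finitely many other points. Let $\rho$ be a smooth local potential of $K(\omega_1+\omega_2)$. The function $\log u+\rho$ is continuous with values in $[-\infty,\infty)$, and plurisubharmonic where it is finite. Where it equals $-\infty$ the sub-mean value inequality is trivial, so it is plurisubharmonic everywhere. Thus the formula for $\Xi$ defines a closed positive current on all of $\Sigma\times\Sigma$, in the class of $K(\omega_1+\omega_2)$.

Near a point of $\mathcal D$, use the same coordinate on both factors and call its two copies $z$ and $w$. The function
\[
\psi=\log\frac{u}{|z-w|^2}+\rho
\]
is plurisubharmonic off $\mathcal D$, and it is bounded above because $F$ is Lipschitz. Hence it extends plurisubharmonically across $\mathcal D$. This shows that
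\[
R=\Xi-[\mathcal D]
\]
is a closed positive current. If $F$ is an immersion at $p$, then $\psi$ is also bounded below near $(p,p)$. So the potentials of $R$ are locally bounded outside a finite set, and Lemma \ref{lem:MA} applies. As $\mathcal D\cdot\mathcal D=\chi(\Sigma)$, the total mass of $R\wedge R$ is
\begin{equation}\label{eq:mass}
\{R\}^2=2K^2\theta^2-4K\theta+\chi(\Sigma).
\end{equation}
We bound this mass from below on three disjoint sets.

(i) The open set $\{u>0\}$ has mass at least $\varepsilon\theta^2$.

(ii) Let $p\ne q$ and $F(p)=F(q)$. In coordinates centred at $p$ and $q$ we have $u\le C(|z|^{2m(p)}+|w|^{2m(q)})$. So the point $(p,q)$ has mass at least $m(p)m(q)$.

(iii) Let $m=m(p)\ge2$ and put $P=(z^m-w^m)/(z-w)$. By \eqref{eq:branch} and the identity $w^m=z^m-(z-w)P$,
\[
\frac{|F(z)-F(w)|}{|z-w|}\le C(|P|+|z|^m+|w|^m)\le C'(|P|+|z|^m).
\]
Since $P(0,w)=w^{m-1}$, the ideal $(P,z^m)$ has codimension $m(m-1)$. So the point $(p,p)$ has mass at least $m(m-1)$.

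The contributions (ii) and (iii) of all ordered pairs in $F^{-1}(x)$ add up to $m_x(m_x-1)$. Comparison with \eqref{eq:mass} proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $u=\frac12|F(p)-F(q)|^2$. By Lemma \ref{lem:key} we may take $K=\frac32$ and $\varepsilon=\frac12$ in Proposition \ref{prop:global}. Since $d=2\theta$, the right-hand side becomes $4\theta^2-6\theta=d(d-3)$. This proves (1).

For (2), apply Lemma \ref{lem:key} to the disjoint union of the two curves and restrict to $\Sigma\times\Sigma'$. There $u$ has finitely many zeros and no diagonal has to be removed. The total mass of $\Xi\wedge\Xi$ is $\frac92\theta\theta'$. By (i) and (ii) it is at least $\frac12\theta\theta'+\sum_xm_xm'_x$. Hence $\sum_xm_xm'_x\le4\theta\theta'=dd'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:leg}]
By Section 2, $\Sigma$ is an unbranched cover, of some degree $e$, of a simple pseudoholomorphic curve $\Sigma'$. Then \eqref{eq:main} gives
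\[
2g-2=-e\chi(\Sigma')\le d\Bigl(\frac de-3\Bigr)\le d(d-3).
\]
The second form of the inequality follows from the Gauss equation and the Gauss--Bonnet theorem, which give $\int_\Sigma|\mathbf B|^2=2\Area(\Sigma)-4\pi\chi(\Sigma)$.
\end{proof}

\section{Genus bounds in other ambient manifolds}

In this section $N$ is a closed almost Hermitian manifold with Levi-Civita connection $\nabla$, and $\mathcal H\subset TN$ is a $J$-invariant subbundle such that
\begin{equation}\label{eq:NK}
(\nabla_XJ)X=0\qquad\text{for all }X\in\mathcal H .
\end{equation}
When $\mathcal H=TN$ this is the definition of a nearly K\"ahler manifold.

\begin{prop}\label{prop:general}
There is a constant $C=C(N,\mathcal H)$ such that every simple closed pseudoholomorphic curve tangent to $\mathcal H$ satisfies
\[
-\chi(\Sigma)+\sum_xm_x(m_x-1)\le C\Area(\Sigma)^2 .
\]
\end{prop}

\begin{proof}
Since $\nabla_XJ$ anticommutes with $J$, condition \eqref{eq:NK} implies $(\nabla_XJ)JX=0$ on $\mathcal H$. The tension field of a curve is $(\nabla_{F_2}J)F_1-(\nabla_{F_1}J)F_2$, so curves tangent to $\mathcal H$ are harmonic maps.

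Let $r$ be the distance function on $N\times N$. Fix a smooth function $u$ on $N\times N$ that is positive off the diagonal and equal to $r^2$ near it. Consider a holomorphic disc in $\Sigma\times\Sigma$ whose first coordinate vector maps to $(X,Y)\in\mathcal H_x\oplus\mathcal H_y$, with $x\neq y$ and $|X|^2+|Y|^2\le1$. By Proposition \ref{prop:global} with $\varepsilon=0$, it suffices to bound $\Delta\log u$ below by a constant depending only on $N$ and $\mathcal H$. By harmonicity, $\Delta\log u$ is the sum of the values of the Hessian of $\log u$ on $(X,Y)$ and on $(J_xX,J_yY)$. So only small $r$ matters.

Identify $T_yN$ with $T_xN$ by parallel transport along the minimizing geodesic, and let $n$ be its unit direction at $x$. Write $J=J_x$. Then $J_y=J+r\nabla_nJ+O(r^2)$. Put
\[
U=Y-X,\qquad V=J_yY-JX .
\]
On $(X,Y)$, the differential of $\frac12r^2$ is $r\ip nU$ and its Hessian is $|U|^2+O(r^2)$. Therefore
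\[
r^2\Delta\log r=|U|^2+|V|^2-2\ip Un^2-2\ip Vn^2+O(r^2).
\]
Rotate the coordinate of the disc so that $\ip Vn=0$, and write $U=\lambda n+U^\perp$ with $U^\perp\perp n$. Then
\begin{equation}\label{eq:gen}
r^2\Delta\log r=2|U^\perp|^2+|V|^2-|U|^2+O(r^2).
\end{equation}
As $J$ is orthogonal, $\ip{(\nabla_nJ)X}{JX}=0$, and so
\[
|V|^2-|U|^2=-2\ip{(J_y-J)Y}{JX}=-2r\ip{(\nabla_nJ)U}{JX}+O(r^2).
\]
By \eqref{eq:NK} we have $|(\nabla_nJ)n|\le C\dist(n,\mathcal H_x)$. Moreover
\[
|\lambda|\dist(n,\mathcal H_x)\le\dist(U,\mathcal H_x)+|U^\perp|\le Cr+|U^\perp| .
\]
Hence $|(\nabla_nJ)U|\le C(r+|U^\perp|)$. Now \eqref{eq:gen} gives
\[
r^2\Delta\log r\ge2|U^\perp|^2-Cr|U^\perp|-Cr^2\ge-C'r^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
The inequality $-\chi\le C\Area^2$ passes to disjoint unions and unbranched covers. Thus Proposition \ref{prop:general} gives it for all immersed curves tangent to $\mathcal H$, which proves (1). In the other cases we may assume that $\Sigma$ is connected, and we may replace it by a cover of bounded degree.

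(2) Let $(Z,I)$ be the K\"ahler--Einstein surface, and assume that $\Sigma$ is oriented. Let $S\to Z$ be the bundle of orthogonal complex structures on $T_zZ$ that anticommute with $I$. It is the unit circle bundle of the canonical bundle. Give $S$ the connection metric, and let $\mathcal H$ be the horizontal distribution with its tautological complex structure $J$. Extend $J$ to $N=S\times\Sph^1$ by sending the unit vertical field to the unit field of $\Sph^1$.

Along a horizontal geodesic with velocity $X$, the projection of $JX$ to $Z$ is parallel. So $(\nabla_XJ)X=\nabla_X(JX)$ is vertical, and by O'Neill's formula it is proportional to the curvature of $S$ evaluated on $(X,JX)$. By the Einstein condition this is a multiple of $\ip{IX}{JX}$, which vanishes because $IJ$ is skew. Thus \eqref{eq:NK} holds.

An oriented Lagrangian plane is a complex line for exactly one point of $S$, so $\Sigma$ lifts to $S$. The connection form pulls back to the mean curvature form up to a constant factor. Hence the lift of a minimal $\Sigma$ is horizontal, isometric and pseudoholomorphic.

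(3) By Myers' theorem we may pass to the universal cover $S$ of the Sasakian Einstein manifold. Its cone is simply connected, K\"ahler and Ricci-flat, so it carries a parallel holomorphic volume form $\Omega$, of modulus one on unitary frames. On the contact distribution $\mathcal H$ define $J$ by $\ip{JX}Y=\Re\Omega(\partial_r,X,Y)$, where $\partial_r$ is the radial field. Extend $J$ to $S\times\Sph^1$ as before, using the Reeb field. A geodesic that starts tangent to $\mathcal H$ stays tangent to it. Along it $\ip{\nabla_X(JX)}{Y}=\Re\Omega(X,X,Y)=0$, which is \eqref{eq:NK}. The cone over $\Sigma$ has constant phase, and the Reeb flow is isometric and rotates the phase. After applying this flow, $\Sigma$ is pseudoholomorphic.
\end{proof}

\section{More results and discussions}

\begin{proof}[Proof of Corollary \ref{cor:cones}]
By \cite{DSS} (see also \cite{BR, DW}), the link is a finite sum of closed pseudoholomorphic curves with positive integer multiplicities. So its support is the image of a simple curve of area $4\pi\theta$, with $1\le\theta\le\Theta$. Let $g_1,\dots,g_l$ be the genera of the components of the domain. Each component has area at least $4\pi$, so $l\le\theta$. By \eqref{eq:main},
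\[
\sum_jg_j+\sum_x\binom{m_x}2\le l+2\theta^2-3\theta\le2\Theta(\Theta-1).
\]
Every singular point has $m_x\ge2$, which gives the stated bound. The link is obtained from boundedly many surfaces of bounded genus by identifying boundedly many points. This leaves finitely many homeomorphism types.
\end{proof}

\begin{cor}
Fix a homology class in a closed Calabi--Yau $3$-fold, or in a closed manifold with a torsion-free $G_2$-structure. The links of the tangent cones of all special Lagrangian, respectively associative, integral cycles in this class have finitely many homeomorphism types.
\end{cor}

\begin{proof}
The calibration fixes the mass, and the monotonicity formula then bounds the density at every point. The tangent cones are calibrated, so Corollary \ref{cor:cones} applies.
\end{proof}

Compactness theorems for parametrized surfaces, such as that of Chen and Ma \cite{CM} for Hamiltonian stationary Lagrangian surfaces, assume a genus bound. For minimal Lagrangian surfaces this assumption can now be dropped.

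\begin{cor}
Consider a sequence of closed connected oriented immersed minimal Lagrangian surfaces of bounded area in a closed K\"ahler--Einstein surface. A subsequence converges in the sense of Gromov, without loss of area, to a nodal surface whose nonconstant components are branched minimal Lagrangian immersions.
\end{cor}

\begin{proof}
The genus is bounded by Theorem \ref{thm:general}. Apply Gromov's compactness theorem \cite{Hu} to the pseudoholomorphic lifts constructed in Section 4. The limit is again tangent to $\mathcal H$.
\end{proof}

\begin{rem}
These results have no local version. Let $P$ be a polynomial with many simple roots, all near $0$, and let $\epsilon$ be small. The complex curve $w^2=\epsilon P(z)$ is special Lagrangian after a hyperk\"ahler rotation. In the unit ball it has area close to $2\pi$ and arbitrarily large genus.
\end{rem}

We close with two statements that we have not been able to prove. The first is an analogue for the area of Chern's discreteness conjecture for $|\mathbf B|^2$.

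\begin{conj}
The areas of closed minimal Legendrian surfaces in $\Sph^5$ take finitely many values in each bounded interval.
\end{conj}

A nonminimal CSL surface is not pseudoholomorphic, so Lemma \ref{lem:key} does not apply to it. We still expect the following.

\begin{conj}
The genus of a closed CSL surface in $\Sph^5$ with mean curvature vector $\mathbf H$ is bounded in terms of $\int(1+|\mathbf H|^2)$.
\end{conj}

\appendix
\section{Examples}

We prove Theorem \ref{thm:sharp}. We first find a connected family of minimal Legendrian triangles with angles $\pi/k,\pi/3,\pi/3$ and area less than $\pi/k$. We then show that one of them closes up under reflection. Throughout, $k$ is large and
\[
\delta=\frac\pi3-\frac\pi k,\qquad A_0=0.95\,\frac\pi k,\qquad \zeta=e^{i\pi/3}.
\]

\subsection{The Gauss equation}
Let $T\subset\C$ be the triangle with apex $0$ and base $[1,\zeta]$. Let $E$ be the quotient of $\C$ by the lattice generated by $\sqrt3e^{i\pi/6}$ and $\sqrt3i$. It is tiled by six copies of $T$. Call a function on $E$ \emph{symmetric} if it is invariant under $w\mapsto\zeta w$ and $w\mapsto\bar w$. It is then invariant under the reflections in the three sides of $T$ and in the altitude from $0$.

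Let $G$ be the mean-zero solution of $-\Delta G=\delta_0-1/|E|$. It differs from $-\frac1{2\pi}\log\dist(w,0)$ by a bounded function. So $G$ is bounded below, and $e^{sG}$ is integrable for $0\le s<4\pi$. For $A\in[0,A_0]$ and symmetric probability densities $f_1,f_2$ on $E$, define
\[
v=6\delta\,G+6A\,G*f_1-6(\delta+A)\,G*f_2,\qquad
\Phi_A(f_1,f_2)=\Bigl(\frac{e^{2v}}{\int e^{2v}},\frac{e^{-4v}}{\int e^{-4v}}\Bigr).
\]
Since $v$ has mean zero, both denominators are at least $|E|$. Fix $q>1$ with $12(\delta+A_0)q<4\pi$. In this subsection constants may depend on $k$.

Suppose $w$ is within $\epsilon$ of both $\zeta^jw'$ and $\zeta^{j+1}w'$. Then $\zeta^2w=\zeta w-w$ is within $2\epsilon$ of $0$, and so is $w$. Any four of the six points $\zeta^jw'$ include two consecutive ones. Therefore
\[
\sum_{j=0}^5G(w-\zeta^jw')\le3\max_jG(w-\zeta^jw')+3G(w)+C .
\]
Using the symmetry of $f_2$ and $A\le\delta$, we get
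\[
-4v(w)\le12(\delta+A)\int_E\max_jG(w-\zeta^jw')\,f_2(w')\,dw'+C .
\]
By Jensen's inequality, the second component of $\Phi_A$ has $L^q$ norm at most a constant $C_2$, independent of $A,f_1,f_2$.

Now suppose $\|f_2\|_{L^q}\le C_2$, so that $G*f_2$ is uniformly bounded, and $f_1\le C_1e^{12\delta G}$ with $C_1\geq1$. Choose $\tau$ with $12A_0<\tau<4\pi-12\delta$. The inequalities of Jensen and H\"older give
\[
e^{\tau G*f_1}\le C_1\,e^{\tau G}*e^{12\delta G}\le CC_1 .
\]
So the first component of $\Phi_A$ is at most $CC_1^{12A_0/\tau}e^{12\delta G}$. This is at most $C_1e^{12\delta G}$ once $C_1$ is large.

The two bounds on $(f_1,f_2)$ therefore define a nonempty closed bounded convex set $\mathcal C\subset L^q\times L^q$ that is preserved by every $\Phi_A$. Convolution with $G$ is compact from $L^q$ to $C^0$, so $\Phi$ is continuous and compact on $[0,A_0]\times\mathcal C$. Compose it with a retraction onto $\mathcal C$ and apply the Leray--Schauder continuation theorem \cite{LeS}. This gives a compact connected set $\mathcal S$ of fixed points $(A,f_1,f_2)$ that meets both $A=0$ and $A=A_0$.

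For a point of $\mathcal S$ with $A>0$, put $e^{2U}=6Af_1$. Then $U-v$ is constant, so for some $c>0$
\begin{equation}\label{eq:gauss}
-\Delta U=e^{2U}-2c^2e^{-4U}\ \text{ on }E\setminus\{0\},\qquad U=-\Bigl(1-\frac3k\Bigr)\log|w|+O(1)\ \text{ near }0 .
\end{equation}
The triangle $T$ has area $A$ in the metric $e^{2U}|dw|^2$.

\subsection{Minimal Legendrian triangles}
Let $\Gamma$ be the reflection group of the hyperbolic triangle with angles $\pi/k,\pi/3,\pi/3$. Glue copies of $T$ according to $\Gamma$, with $2k$ copies around each apex, to obtain a simply connected surface $\widetilde\Sigma$. The metric $e^{2U}|dw|^2$ and the cubic form $\sigma=c\Re(dw^3)$ extend to $\Gamma$-invariant tensors.

At an apex use the coordinate $z=w^{3/k}$. Then $dw^3=(k/3)^3z^{k-3}dz^3$, and by \eqref{eq:gauss} the conformal factor is bounded above and below. By removal of singularities and elliptic regularity the metric is smooth there.

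The form $\sigma$ is the real part of a holomorphic cubic differential, and \eqref{eq:gauss} says that the Gauss curvature is $1-\frac12|\sigma|^2$. These are the Codazzi and Gauss equations of a minimal Legendrian surface. So there is an isometric minimal Legendrian immersion $F:\widetilde\Sigma\to\Sph^5$ with cubic form $\ip{\mathbf B(\cdot,\cdot)}{i\,dF(\cdot)}=\sigma$, unique up to $U(3)$.

By uniqueness, $F$ is equivariant under a homomorphism $\varrho:\Gamma\to U(3)$. Number the sides of $T$ so that the base is the third. Along side $j$, the image under $\varrho$ of the corresponding reflection fixes $F$ and its tangential derivative, and reverses the conormal derivative. It is therefore the complex reflection of order two in a plane $n_j^\perp$, where $|n_j|=1$, and $F$ maps side $j$ into $n_j^\perp$. Let $(\cdot,\cdot)$ be the Hermitian product. Evaluating at the vertices gives
\begin{equation}\label{eq:gram}
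|(n_1,n_2)|=\cos\frac\pi k,\qquad|(n_1,n_3)|=|(n_2,n_3)|=\frac12 .
\end{equation}

Put $h=(F,F(0))$. The reflection in the altitude preserves the metric and reverses $\sigma$, so it is induced by an antiunitary map fixing $F(0)$. Hence $h$ is real on the altitude, and $|h|$ has the same value $\kappa$ at both ends of the base. Projecting $n_2$ and $n_3$ to $n_1^\perp$, we find
\begin{equation}\label{eq:det}
|\det(n_1,n_2,n_3)|^2=\tfrac34(1-\kappa^2)\sin^2\frac\pi k .
\end{equation}

The function $h\in C^0(T)$ depends continuously on the point of $\mathcal S$, if we set $h\equiv1$ when $A=0$. Away from the apex this follows from elliptic regularity and the frame equations. Near the apex, and as $A\to0$, it follows from the bound $e^{2U}\le C(k)A|w|^{6/k-2}$.

\begin{lem}\label{lem:close}
For large $k$ there is a point of $\mathcal S$ with $\kappa=1/\sqrt3$.
\end{lem}

\begin{proof}
For $w\in T\setminus\{0\}$, the flat disc of radius $|w|/2$ about $w$ contains no apex and meets a bounded number of triangles. On it $F$ is a harmonic map of energy $O(1/k)$. The $\varepsilon$-regularity theorem \cite{SU} gives $|dF|\le Ck^{-1/2}/|w|$ in the flat metric, with an absolute constant $C$. So $F$ oscillates by $O(k^{-1/2})$ on each segment of $T$ parallel to the base. Every such segment meets the altitude. Hence, as $k\to\infty$ and uniformly on $\mathcal S$,
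\[
\Im h=o(1)\ \text{ on }T,\qquad |h|=\kappa+o(1)\ \text{ on the base}.
\]

Suppose the lemma fails. Then $\kappa>1/\sqrt3$ on the connected set $\mathcal S$, and $x=\Re h$ satisfies $|x|>0.57$ on the base. In the induced metric $\Delta x=-2x$ and $|\nabla x|\le1$, and $x$ is even across the two sides through $0$. Whenever $x\ge0$ on $T$, the minimum principle gives $x>0.57$ on $T$. Since $\min_Tx$ is continuous on $\mathcal S$ and equals $1$ at $A=0$, we have $x>0.57$ on $T$ throughout $\mathcal S$.

Consider the affine coordinates $\xi=F/h-F(0)\in F(0)^\perp\cong\C^2$. Since $\det(F,e_1,e_2)$ is a unit constant, $d\xi_1\wedge d\xi_2$ is a unit constant times $h^{-3}dA$. Each side of $T$ is mapped into a complex affine line, on which $\xi_1d\xi_2$ is exact. By Stokes' theorem, the integral of $d\xi_1\wedge d\xi_2$ over $T$ equals its integral over the straight triangle with the same vertices. One vertex is the origin. The other two have length $\sqrt{\kappa^{-2}-1}$ and lie on complex lines at angle $\pi/k$. Therefore
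\begin{equation}\label{eq:period}
(1+o(1))\int_Tx^{-3}dA=\Bigl|\int_Th^{-3}dA\Bigr|=\frac{\kappa^{-2}-1}2\,\sin\frac\pi k<\frac\pi k .
\end{equation}

Take a point of $\mathcal S$ with $A=A_0$. As $x\le1$, \eqref{eq:period} gives $\kappa^{-2}\ge2.9-o(1)$, so $x<0.6$ on the base. Test the equation $\Delta x=-2x$ with $\min\{(x-0.6)_+,0.2\}$. This yields
\[
\Area\{x<0.8\}\ge\int_{\{0.6<x<0.8\}}|\nabla x|^2\,dA\ge0.32\Area\{x\ge0.8\}.
\]
So $\Area\{x<0.8\}>0.24A_0$. Since $0.8^{-3}>1.95$, we get $\int_Tx^{-3}dA>1.2A_0=1.14\,\pi/k$. For large $k$ this contradicts \eqref{eq:period}.
\end{proof}

\subsection{The closed surfaces}
\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Take the point given by Lemma \ref{lem:close}; it has $A>0$. By \eqref{eq:det}, the Gram determinant of $n_1,n_2,n_3$ is $\frac12\sin^2(\pi/k)$. Together with \eqref{eq:gram}, this determines the Gram matrix up to complex conjugation and the phases of the $n_j$. So after a unitary or antiunitary transformation the $n_j$ are multiples of
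\[
(1,-1,0),\qquad(1,-e^{2\pi i/k},0),\qquad(0,1,-1).
\]
The corresponding reflections generate the group $G(k,k,3)$ of order $6k^2$. It consists of the monomial matrices whose nonzero entries are $k$th roots of unity with product $1$.

The vertex stabilizers of $\Gamma$ inject under $\varrho$, and $\det\varrho$ is the orientation character. Hence $\Sigma=\widetilde\Sigma/\ker\varrho$ is a closed connected oriented surface made of $6k^2$ triangles, and $F$ descends to an immersion of $\Sigma$. Each triangle has total curvature $-\delta$. Thus
\[
\chi(\Sigma)=3k-k^2,\qquad\Area(\Sigma)\le6k^2A_0<6\pi k,
\]
which means that $g=\frac12(k-1)(k-2)$ and $d<3k$.

It remains to show that $F$ is simple. Let $\Sigma\to\Sigma'$ be the unbranched covering of the underlying simple curve, and let $e$ be its degree. The group $G(k,k,3)$ acts on $\Sigma'$, and it acts faithfully because the image of $F$ spans $\C^3$. Hurwitz's bound, applied to the orientation-preserving subgroup, gives $3k^2\le42(k^2-3k)/e$. So $e<14$.

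The fibre through the apex $0$ is permuted by the dihedral stabilizer of $0$, which has order $2k$. For $k\ge42$, every point of this fibre therefore has a stabilizer of order greater than $6$. So it is an apex $\gamma\cdot0$, where $\gamma\in G(k,k,3)$ fixes $F(0)$. But $F(0)$ is a multiple of $(0,0,1)$, and its stabilizer is exactly that dihedral group. Hence $\gamma\cdot0=0$ and $e=1$.
\end{proof}

\end{document}
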